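\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title{\bf Optimal Regularity for Solutions to Nonlocal Bellman Equations with Two Operators in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an interior $C^{2\sigma-1+\eps}$ estimate for viscosity solutions of Bellman equations in the plane with two uniformly elliptic integro-differential operators of order $\sigma\in(1,2)$. The ellipticity constants are arbitrary, and the kernels need not be symmetric, homogeneous or smooth. We show that the exponent $2\sigma-1$ cannot be increased, even for generators of stable processes and smooth running costs. We also find the exact regularity threshold for every pair of stable generators on the line.
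\end{abstract}

\section{Introduction}

Bellman equations describe the value functions of stochastic optimal control problems. Their simplest nonlinear instance,
\begin{align}\label{eq:Intro}
\min\left\{L_{1}u+f_{1},\,L_{2}u+f_{2}\right\}=0,
\end{align}
corresponds to a controller who may switch freely between two Markov processes. For uniformly elliptic second order operators it was solved by Br\'ezis and Evans~\cite{BE}, before the general $C^{2,\alpha}$ theory of Evans~\cite{Evans} and Krylov~\cite{Krylov}. They asked whether smooth data force $u\in C^{2,\alpha}$ for every $\alpha<1$, that is, whether the solution gains almost a full derivative beyond the order of the equation; see~\cite[Open problem 1]{Brezis}, \cite[Remark 4.2]{BE} and~\cite[Section 4.5]{FR22}. The equation was studied as a free transmission problem in~\cite{AM}. Caffarelli, De Silva and Savin~\cite{CDS} proved the optimal $C^{2,1}$ estimate for two constant coefficient operators in the plane. Recently Fern\'andez-Real~\cite{F26} showed that in dimension four the gain can be arbitrarily small, and that the planar estimate fails for three operators.

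Less is known when the two processes are pure jump processes, with generators of the same order $\sigma<2$. Abels and Kassmann~\cite{AK} studied this nonlocal counterpart of the problem of Br\'ezis and Evans and obtained strong solutions. For general Bellman equations with symmetric kernels, Caffarelli and Silvestre~\cite{CS} proved that solutions are $C^{\sigma+\alpha}$ for some $\alpha>0$. Schauder estimates, including the case of rough kernels, can be found in~\cite{JX,Serra}, and kernels which are not symmetric were treated in~\cite{CD,DZ}. The monograph~\cite{FR24} gives an account of the subject. In all of these results $\alpha$ is a small unspecified number which depends on the ellipticity constants. To our knowledge, the optimal gain for \eqref{eq:Intro} with two nonlocal operators of the same order has not been determined in any dimension.

Here we determine it in dimensions one and two, for $\sigma\in(1,2)$ and the class of all kernels comparable to $|z|^{-d-\sigma}$. The largest gain which holds for all ellipticity constants is $\sigma-1$. More precisely, solutions with H\"older data of the appropriate order belong to $C^{2\sigma-1+\eps}$, where only $\eps>0$ depends on the ellipticity ratio (Theorem \ref{thm:Main}). On the other hand, for every $\beta>\sigma-1$ there are two stable generators and smooth running costs for which a solution is not $C^{\sigma+\beta}$ (Corollary \ref{cor:Sharp}). Thus the nonlocal form of the question of Br\'ezis and Evans has a negative answer, and $C^{2}$ regularity holds throughout the class exactly when $\sigma\geq 3/2$. As $\sigma\to2$, the exponent $2\sigma-1$ tends to that of~\cite{CDS}. For two given stable generators on the line we compute the threshold explicitly (Theorems \ref{thm:Example} and \ref{thm:Line}). Our estimate appears to be new for symmetric kernels as well, but we do not know whether it is optimal in that subclass. We obtain no positive result for $d\geq3$, and we do not track the constants as $\sigma\to2$.

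As in~\cite{AM,CDS}, we work with the switching function $q=L_{1}u+f_{1}-L_{2}u-f_{2}$. A blow-up argument of the type used in~\cite{Serra,Simon} reduces the estimate to a Liouville theorem for $q$. To prove it, we apply an inequality of Kato type~\cite{Kato} to the increments of $q$ and keep the nonlocal remainder, which measures how much these increments change sign. In the plane the remainder vanishes if $q$ grows no faster than $|x|^{\sigma-1}$, and then $q$ is a monotone function of one variable. Comparison with translates was used in a similar spirit for nonlocal minimal surfaces in~\cite{CSV,SV}. Two difficulties arise. First, $q$ is too rough for Kato's inequality, so we replace its increments by exact smooth solutions of nearby equations. Second, at the critical growth the remainder is only known to be finite, and a further blow-down is needed. The nonlocal Evans--Krylov theorem is not used.

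Section \ref{sec:Prelim} introduces the assumptions and collects facts about linear equations. Section \ref{sec:Reg} contains the regularity theory. The Liouville theorem is proved in Subsection \ref{sub:Entire}. It is applied to classical solutions in Subsection \ref{sub:Classical}, and the result is extended to viscosity solutions in Subsection \ref{sub:Visc}. The solutions which show optimality are constructed in Section \ref{sec:Examples}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Notation and Assumptions}

We fix $\sigma\in(1,2)$ and $0<\lambda\leq\Lambda$. For a non-integer $s>0$, $C^{s}$ is the H\"older space of bounded functions on $\R^{d}$, with norm $\|\cdot\|_{s}$, and $\|\cdot\|_{0}$ is the supremum norm. We will often use the interpolation inequality
\begin{align}\label{eq:Interp}
\|u\|_{s'}\leq C\|u\|_{s}^{s'/s}\|u\|_{0}^{1-s'/s},\quad 0<s'<s.
\end{align}
For $\beta\in(0,1)$ and a possibly unbounded function $V$, let $[V]_{\beta}:=\sup_{x\neq y}|V(x)-V(y)|/|x-y|^{\beta}$. The space $C_{b}^{\infty}$ consists of the functions which are bounded together with all their derivatives. We set
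\begin{align*}
p(x):=(1+|x|^{2})^{1/2},\qquad\omega(x):=p(x)^{-d-\sigma}.
\end{align*}
We fix an even mollifier $\eta$ which is positive in $B_{1}$ and vanishes outside, and let $\eta_{r}:=r^{-d}\eta(\cdot/r)$.

For a measurable function $K$ with $|K|_{*}:=\sup_{z\neq0}|z|^{d+\sigma}|K(z)|<\infty$, let
\begin{align*}
L_{K}u(x):=\int_{\R^{d}}\delta u(x,z)K(z)\,dz,\qquad\delta u(x,z):=u(x+z)-u(x)-Du(x)\cdot z.
\end{align*}
The adjoint $L_{K}^{*}$ has kernel $K(-z)$. Splitting the integral at $|z|=p(x)/2$, we find
\begin{align}\label{eq:Weight}
|L_{K}\omega|\leq C|K|_{*}\,\omega,\qquad|L_{K}\varphi|\leq C_{\varphi}|K|_{*}\,\omega\quad\text{for }\varphi\in C_{c}^{\infty}.
\end{align}
Hence $L_{K}V$ is defined as a distribution whenever $|V|\leq Cp$. The operators $L_{K}$ commute with translations and mollifications, and on $C_{b}^{\infty}$ they commute with each other. We denote by $\K$ the class of kernels satisfying
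\begin{align*}
\lambda|z|^{-d-\sigma}\leq K(z)\leq\Lambda|z|^{-d-\sigma}.
\end{align*}
It is invariant under rotations, reflections and the scalings $K\mapsto R^{d+\sigma}K(R\,\cdot)$.

We study the Bellman equation
\begin{align}\label{eq:HJB}
\min_{j=1,2}\left(\A^{j}u+f_{j}\right)=0,\qquad\A^{j}u(x):=L_{K_{j}(x,\cdot)}u(x)+b_{j}(x)\cdot Du(x).
\end{align}

\begin{assumption}\label{as:Coef}
The exponent $\beta\in(0,1)$ satisfies $\sigma+\beta\neq2$, and there is $M>0$ such that the following hold for $j=1,2$ and $x,y\in\R^{d}$.
\begin{itemize}
\item[(i)] $K_{j}(x,\cdot)\in\K$ and $|K_{j}(x,\cdot)-K_{j}(y,\cdot)|_{*}\leq M|x-y|^{\beta}$.
\item[(ii)] $\|b_{j}\|_{\beta}\leq M$ and $f_{j}\in C^{\beta}$.
\end{itemize}
\end{assumption}

We write $\|f\|_{\beta}:=\|f_{1}\|_{\beta}+\|f_{2}\|_{\beta}$. Our solutions will belong to $C^{\beta}$, so discount terms can be included in $f_{j}$. To measure lower order terms, we fix $\gamma$ with
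\begin{align*}
\max\{\sigma,\,1+\beta,\,\lfloor\sigma+\beta\rfloor\}<\gamma<\sigma+\beta.
\end{align*}

\begin{definition}
A bounded continuous function $u$ on $\R^{d}$ is a viscosity solution to \eqref{eq:HJB} in an open set $O$ if, for every $\varphi\in C_{b}^{2}(\R^{d})$, the quantity $\min_{j}(\A^{j}\varphi+f_{j})$ is nonnegative at the global maximum points of $u-\varphi$ which lie in $O$, and nonpositive at the global minimum points which lie in $O$.
\end{definition}

\subsection{Preliminary Estimates}

The dimension is arbitrary in this subsection. We take the following theorem from Dong and Kim~\cite{DK}.

\begin{theorem}\label{thm:DK}
Let $K\in\K$, $\beta\in(0,1)$ and $\sigma+\beta\neq2$. Then $L_{K}-1$ is an isomorphism from $C^{\sigma+\beta}$ onto $C^{\beta}$, and the norm of its inverse is bounded in terms of $d,\sigma,\lambda,\Lambda,\beta$.
\end{theorem}

\begin{lemma}\label{lem:Bounds}
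Let $\beta\in(0,1)$, $\sigma+\beta\neq2$ and $u\in C^{\sigma+\beta}$. Then
\begin{align*}
\|L_{K}u\|_{0}\leq C|K|_{*}\|u\|_{\gamma},\qquad[L_{K}u]_{\beta}\leq C|K|_{*}\|u\|_{\sigma+\beta}.
\end{align*}
\end{lemma}
\begin{proof}
The first bound follows from $|\delta u(x,z)|\leq C\|u\|_{\gamma}\min\{|z|^{\gamma\wedge2},|z|\}$. For the second, let $\rho=|x-y|$. The difference $|\delta u(x,z)-\delta u(y,z)|$ is at most $C\|u\|_{\sigma+\beta}$ times
\begin{align*}
\min\{|z|^{\sigma+\beta},|z|\rho^{\sigma+\beta-1}\}\ \text{ if }\sigma+\beta<2,\qquad\min\{|z|^{2}\rho^{\sigma+\beta-2},|z|^{\sigma+\beta-1}\rho\}\ \text{ if }\sigma+\beta>2.
\end{align*}
In both cases integration against $|z|^{-d-\sigma}$ gives $C\rho^{\beta}$.
\end{proof}

In particular, $\A^{j}:C^{\sigma+\beta}\to C^{\beta}$ is bounded. For $\zeta\in C_{c}^{\infty}$ we have
\begin{align}\label{eq:Comm}
\A^{j}(\zeta u)-\zeta\A^{j}u=u\A^{j}\zeta+\int_{\R^{d}}\left(\zeta(\cdot+z)-\zeta\right)\left(u(\cdot+z)-u\right)K_{j}(\cdot,z)\,dz.
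\end{align}
Since $\|w(\cdot+z)-w\|_{\beta}\leq C\min\{|z|\,\|w\|_{1+\beta},\|w\|_{\beta}\}$, the $C^{\beta}$ norm of \eqref{eq:Comm} is at most $C\|\zeta\|_{C^{3}}\|u\|_{1+\beta}$.

\begin{lemma}\label{lem:Max}
Let Assumption \ref{as:Coef} hold and let $w\in C^{\sigma+\beta}$. There are points $x_{n}$ such that $w(x_{n})\to\sup w$ and $\limsup_{n}\A^{j}w(x_{n})\leq0$ for $j=1,2$. If $w\in C_{b}^{\infty}$, then also $\limsup_{n}\Delta w(x_{n})\leq0$.
\end{lemma}
\begin{proof}
Take a maximum point $x_{n}$ of $w-p/n$, and note that $\A^{j}p$ and $\Delta p$ are bounded.
\end{proof}

\begin{lemma}\label{lem:Linear}
Let $\A$ be an operator of the form in \eqref{eq:HJB} whose coefficients $K,b$ satisfy Assumption \ref{as:Coef}. Then
\begin{align*}
\|u\|_{\sigma+\beta}\leq C\left(\|\A u\|_{\beta}+\|u\|_{0}\right),\quad u\in C^{\sigma+\beta},
\end{align*}
where $C=C(d,\sigma,\lambda,\Lambda,\beta,M)$. If $c\in C^{\beta}$ and $\inf c>0$, then $\A-c:C^{\sigma+\beta}\to C^{\beta}$ is an isomorphism.
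\end{lemma}
\begin{proof}
Let $0\leq\zeta\leq1$ be a cutoff function which equals $1$ on $B_{\rho}(x_{0})$ and is supported in $B_{2\rho}(x_{0})$, and let $L:=L_{K(x_{0},\cdot)}$. By Lemma \ref{lem:Bounds},
\begin{align*}
\|\zeta(Lu-\A u)\|_{\beta}\leq C\rho^{\beta}\|u\|_{\sigma+\beta}+C_{\rho}\|u\|_{\gamma}.
\end{align*}
Theorem \ref{thm:DK} and \eqref{eq:Comm}, written for $L$, now give
\begin{align*}
\|\zeta u\|_{\sigma+\beta}\leq C\rho^{\beta}\|u\|_{\sigma+\beta}+C_{\rho}\left(\|\A u\|_{\beta}+\|u\|_{\gamma}\right).
\end{align*}
Since $\|u\|_{\sigma+\beta}\leq C\sup_{x_{0}}\|\zeta u\|_{\sigma+\beta}+C_{\rho}\|u\|_{\gamma}$, the estimate follows by fixing a small $\rho$ and using \eqref{eq:Interp}. Lemma \ref{lem:Max} yields $\|u\|_{0}\leq\|(\A-c)u\|_{0}/\inf c$. The last claim then follows by the method of continuity, starting from $L-1$.
\end{proof}

\begin{lemma}\label{lem:Viscous}
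Let $L_{1},L_{2}$ have kernels in $\K$, let $\theta_{1},\theta_{2},g\in C_{b}^{\infty}$ with $\theta_{j}\geq0$, and let $\kappa,\eps>0$. Then the equation
\begin{align*}
\kappa\Delta w+\theta_{1}L_{1}w+\theta_{2}L_{2}w-\eps w=g
\end{align*}
has a solution $w\in C_{b}^{\infty}$, and $\|w\|_{0}\leq\|g\|_{0}/\eps$.
\end{lemma}
\begin{proof}
The bound on $\|w\|_{0}$, and hence uniqueness, follow as in Lemma \ref{lem:Max}. For non-integer $s>0$ we have $\|\delta w(\cdot,z)\|_{s}\leq C\min\{|z|^{2}\|w\|_{s+2},|z|\,\|w\|_{s+1}\}$. Therefore $\|L_{j}w\|_{s}\leq\tau\|w\|_{s+2}+C_{\tau}\|w\|_{0}$ for every $\tau>0$. The Schauder estimate for $\kappa\Delta-\eps$ and the method of continuity produce a solution in every $C^{s+2}$.
\end{proof}

\begin{lemma}\label{lem:Compact}
Let $K_{j}^{n}\in\K$ and $L_{K_{1}^{n}}V_{1}^{n}+L_{K_{2}^{n}}V_{2}^{n}=0$. If $|V_{j}^{n}|\leq Cp$ and $V_{j}^{n}\to V_{j}$ locally uniformly, then $L_{K_{1}}V_{1}+L_{K_{2}}V_{2}=0$ for some $K_{1},K_{2}\in\K$.
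\end{lemma}
\begin{proof}
Along a subsequence, $|z|^{d+\sigma}K_{j}^{n}$ converges weakly-$*$ in $L^{\infty}$ to $|z|^{d+\sigma}K_{j}$, with $K_{j}\in\K$. For $\varphi\in C_{c}^{\infty}$ we then have $L_{K_{j}^{n}}^{*}\varphi\to L_{K_{j}}^{*}\varphi$ pointwise. We conclude by \eqref{eq:Weight}, since $p\omega$ is integrable.
\end{proof}

\section{Liouville Theorem and Interior Regularity}\label{sec:Reg}

The blow-up limits of $(-\A^{2}u,\A^{1}u)$ will be objects of the following kind.

\begin{definition}
Let $\beta\in(0,1)$. We call $(V_{1},V_{2})$ a $\beta$-pair if $[V_{1}]_{\beta}+[V_{2}]_{\beta}<\infty$,
\begin{align}\label{eq:Comon}
\left(V_{1}(x)-V_{1}(y)\right)\left(V_{2}(x)-V_{2}(y)\right)\geq0\quad\text{for all }x,y\in\R^{d},
\end{align}
and $L_{K_{1}}V_{1}+L_{K_{2}}V_{2}=0$ in $\R^{d}$ for some $K_{1},K_{2}\in\K$.
\end{definition}

By \eqref{eq:Comon}, each increment of $V_{j}$ lies between $0$ and the corresponding increment of $q:=V_{1}+V_{2}$.

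\subsection{Entire Solutions}\label{sub:Entire}

In this subsection $L_{j}=L_{K_{j}}$ with $K_{j}\in\K$. We measure the sign changes of a function $\phi$ at scale $r$ by
\begin{align*}
N_{r}[\phi]:=|\phi|*\eta_{r}-|\phi*\eta_{r}|=2\min\left\{\phi^{+}*\eta_{r},\,\phi^{-}*\eta_{r}\right\}.
\end{align*}
Since $\eta_{r}\leq C\eta_{s}$ for $s\in[2r,4r]$, we have
\begin{align}\label{eq:Doubling}
r^{-\sigma}N_{r}[\phi]\leq C\int_{2r}^{4r}N_{s}[\phi]\,\frac{ds}{s^{1+\sigma}}.
\end{align}
The next lemma is the main tool of the paper. It holds in every dimension.

\begin{lemma}\label{lem:Kato}
There exist $r_{0}\in(0,1)$ and $C>0$, depending only on $d,\sigma,\lambda,\Lambda$, with the following property. Let $v_{1},v_{2}$ be bounded and uniformly continuous, with $v_{1}v_{2}\geq0$ and $L_{1}v_{1}+L_{2}v_{2}=0$. Then $\phi:=v_{1}+v_{2}$ satisfies, for every $R>0$,
\begin{align}\label{eq:Kato}
\int_{0}^{R}\int_{\R^{d}}N_{r}[\phi](x)\,\omega(x/R)\,dx\,\frac{dr}{r^{1+\sigma}}\leq CR^{-\sigma}\int_{\R^{d}}|\phi*\eta_{r_{0}R}|(x)\,\omega(x/R)\,dx.
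\end{align}
\end{lemma}
\begin{proof}
By scaling we may take $R=1$. Denote the left-hand side of \eqref{eq:Kato} by $E(\phi)$.

\emph{Step 1.} Consider first functions $\phi,\theta_{1},\theta_{2},g\in C_{b}^{\infty}$, with $\theta_{j}\geq0$ and $\theta_{1}+\theta_{2}=1$, which satisfy
\begin{align}\label{eq:Adjoint}
\kappa\Delta\phi+L_{1}(\theta_{1}\phi)+L_{2}(\theta_{2}\phi)-\eps\phi=g
\end{align}
for some $\kappa,\eps\in(0,1]$. Let $S:=\{(x,y):\phi(x)\phi(y)\leq0\}$. We claim that
\begin{align}\label{eq:Diss}
\iint_{S}\frac{|\phi(y)|\,\omega(x)}{|x-y|^{d+\sigma}}\,dx\,dy\leq C\int_{\R^{d}}\left(|\phi|+|g|\right)\omega\,dx.
\end{align}
Let $s:=\operatorname{sgn}\phi$, with $\operatorname{sgn}0=0$, and let $w:=\theta_{j}\phi$. Then $sw=|w|$, $sDw=D|w|$ almost everywhere, and $s(x)w(y)\leq|w(y)|(1-\mathbf{1}_{S}(x,y))$. If $L_{j}^{\tau}$ is the operator with kernel $K_{j}\mathbf{1}_{\{|z|>\tau\}}$, it follows that, for almost every $x$,
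\begin{align*}
s(x)L_{j}^{\tau}w(x)+\lambda\int_{|x-y|>\tau}\mathbf{1}_{S}(x,y)\frac{|w(y)|}{|x-y|^{d+\sigma}}\,dy\leq L_{j}^{\tau}|w|(x).
\end{align*}
By \eqref{eq:Weight}, $\int\omega L_{j}^{\tau}|w|=\int|w|(L_{j}^{\tau})^{*}\omega\leq C\int|w|\omega$. Moreover, $L_{j}^{\tau}w\to L_{j}w$ uniformly as $\tau\to0$. We multiply by $\omega$, integrate, let $\tau\to0$, and sum over $j$. Kato's inequality for the Laplacian gives $\int\omega s\Delta\phi\leq\int|\phi|\Delta\omega\leq C\int|\phi|\omega$. Together with \eqref{eq:Adjoint}, this proves \eqref{eq:Diss}.

\emph{Step 2.} For each $z$, one of the sets $\{\phi\leq0\}$ and $\{\phi\geq0\}$ has measure at least $1/2$ with respect to $\eta_{r}(z-x)\,dx$. Hence
\begin{align*}
N_{r}[\phi](z)\leq4\iint_{S}|\phi(y)|\,\eta_{r}(z-x)\,\eta_{r}(z-y)\,dx\,dy.
\end{align*}
For $r\leq1$ we have $\int\eta_{r}(z-x)\eta_{r}(z-y)\omega(z)\,dz\leq Cr^{-d}\omega(x)\mathbf{1}_{\{|x-y|<2r\}}$. Integrating in $z$ and $r$ and using \eqref{eq:Diss}, we get
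\begin{align*}
E(\phi)\leq C_{1}\int\left(|\phi|+|g|\right)\omega<\infty.
\end{align*}
On the other hand, for $r\leq1/4$, inequality \eqref{eq:Doubling} gives
\begin{align*}
\int|\phi|\,\omega\leq C\int(|\phi|*\eta_{r})\,\omega\leq C\int|\phi*\eta_{r}|\,\omega+C_{2}r^{\sigma}E(\phi).
\end{align*}
We fix $r_{0}\leq1/4$ with $C_{1}C_{2}r_{0}^{\sigma}\leq1/2$. Then every solution to \eqref{eq:Adjoint} satisfies
\begin{align}\label{eq:KatoSmooth}
E(\phi)\leq C\int\left(|\phi*\eta_{r_{0}}|+|g|\right)\omega.
\end{align}

\emph{Step 3.} Now let $v_{1},v_{2},\phi$ be as in the statement, and let $\eps\in(0,1)$. Mollifying both functions at the same small scale, we obtain $\tilde v_{j}\in C_{b}^{\infty}$ with $\|\tilde v_{j}-v_{j}\|_{0}\leq\eps^{2}$ and $L_{1}\tilde v_{1}+L_{2}\tilde v_{2}=0$. Define
\begin{align*}
\tilde\phi:=\tilde v_{1}+\tilde v_{2},\quad a_{j}:=(\tilde v_{j}^{2}+\eps^{4})^{1/2},\quad\theta_{j}:=\frac{a_{j}}{a_{1}+a_{2}},\quad e:=\theta_{1}\tilde\phi-\tilde v_{1}=\frac{a_{1}\tilde v_{2}-a_{2}\tilde v_{1}}{a_{1}+a_{2}}.
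\end{align*}
Since $|v_{1}|v_{2}=|v_{2}|v_{1}$, the last numerator equals
\begin{align*}
a_{1}(\tilde v_{2}-v_{2})-a_{2}(\tilde v_{1}-v_{1})+(a_{1}-|v_{1}|)v_{2}-(a_{2}-|v_{2}|)v_{1}.
\end{align*}
As $|a_{j}-|v_{j}||\leq2\eps^{2}$ and $|v_{j}|\leq2a_{j}$, we find $\|e\|_{0}\leq5\eps^{2}$. Also $\theta_{2}\tilde\phi=\tilde v_{2}-e$, so that
\begin{align}\label{eq:Error}
L_{1}(\theta_{1}\tilde\phi)+L_{2}(\theta_{2}\tilde\phi)=(L_{1}-L_{2})e.
\end{align}
Choose $\kappa\in(0,1]$ with $\kappa\|\Delta\tilde\phi\|_{0}\leq\eps$. By Lemma \ref{lem:Viscous} there is $w\in C_{b}^{\infty}$ such that $\|w\|_{0}\leq5\eps$ and, with $\psi:=(L_{1}-L_{2})w$,
\begin{align*}
\kappa\Delta w+L_{2}w+\theta_{1}\psi-\eps w=-e.
\end{align*}
Applying $L_{1}-L_{2}$ to this equation, we obtain
\begin{align*}
\kappa\Delta\psi+L_{1}(\theta_{1}\psi)+L_{2}(\theta_{2}\psi)-\eps\psi=-(L_{1}-L_{2})e.
\end{align*}
By \eqref{eq:Error}, the function $\phi^{\eps}:=\tilde\phi+\psi$ solves \eqref{eq:Adjoint} with $g=\kappa\Delta\tilde\phi-\eps\tilde\phi$, which tends to $0$ uniformly as $\eps\to0$.

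For $\chi\in C_{c}^{\infty}$ we have $\psi*\chi=w*(L_{1}-L_{2})\chi\to0$ uniformly. Thus $\phi^{\eps}*\eta_{r}\to\phi*\eta_{r}$ uniformly for each $r$, and $\phi^{\eps}\to\phi$ as distributions. The latter implies $\liminf_{\eps}|\phi^{\eps}|*\eta_{r}\geq|\phi|*\eta_{r}$ pointwise. Therefore $\liminf_{\eps}N_{r}[\phi^{\eps}]\geq N_{r}[\phi]$. We apply \eqref{eq:KatoSmooth} to $\phi^{\eps}$ and conclude by Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:OneD}
Let $d=1$, and let $v_{1},v_{2}\geq0$ be bounded and continuous, with $L_{1}v_{1}+L_{2}v_{2}=0$. If $\phi:=v_{1}+v_{2}$ satisfies $\int_{-R}^{R}\phi\leq CR^{\sigma-1}$ for all $R\geq1$, then $\phi=0$.
\end{lemma}
\begin{proof}
Since $p$ is convex, $\delta p\geq0$. If $xz\leq0$ and $|z|\geq4p(x)$, then $\delta p(x,z)\geq|z|/2$. Hence $L_{j}^{*}p\geq c\,p^{1-\sigma}$ for some $c>0$.

Let $H$ be a smooth function with $H(t)=t-2$ for $t\leq1$ and $H(t)=0$ for $t\geq3$. For $R\geq1$ let $p_{R}:=RH(p/R)$. This function is supported in $[-3R,3R]$, and
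\begin{align*}
|p_{R}|\leq CR,\qquad|(p_{R}-p)'|\leq C,\qquad|(p_{R}-p)''|\leq C/R.
\end{align*}
It follows that $L_{j}^{*}p_{R}\geq c\,p^{1-\sigma}-CR^{1-\sigma}$ everywhere, and that $|L_{j}^{*}p_{R}(x)|\leq CR^{2}|x|^{-1-\sigma}$ for $|x|>6R$. Testing the equation with $p_{R}$, we get
\begin{align*}
c\int_{-6R}^{6R}\phi\,p^{1-\sigma}\,dx\leq C\int_{\R}\phi\,\min\left\{R^{1-\sigma},R^{2}|x|^{-1-\sigma}\right\}dx.
\end{align*}
By the growth assumption the right-hand side is bounded in $R$, so $\phi\,p^{1-\sigma}$ is integrable. The minimum is at most $Cp^{1-\sigma}$ and tends to $0$ pointwise as $R\to\infty$. By dominated convergence the right-hand side tends to $0$, and so $\phi=0$.
\end{proof}

\begin{theorem}\label{thm:Liouville}
Let $d\leq2$. There exists $\beta_{0}=\beta_{0}(\sigma,\Lambda/\lambda)\in(\sigma-1,1)$ such that, for $0<\beta\leq\beta_{0}$, both components of every $\beta$-pair are constant.
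\end{theorem}
\begin{proof}
It is enough to show that $q=V_{1}+V_{2}$ is constant. In Steps 1--4 we assume that $\beta\leq\sigma-1$. For $h\in\R^{d}$, the increments $v_{j}:=V_{j}(\cdot+h)-V_{j}$ satisfy the hypotheses of Lemma \ref{lem:Kato}. We denote their sum by $\phi_{h}=q(\cdot+h)-q$.

\emph{Step 1.} Let $\Sigma$ be the closed set of unit vectors $e$ such that $\phi_{te}\geq0$ for all $t>0$. We claim that $q$ is constant if $\Sigma\cup(-\Sigma)$ is the whole unit sphere.

If $d=2$, the circle is connected, so $\Sigma$ meets $-\Sigma$ and $q$ is invariant in one direction. Thus, in suitable coordinates and for both values of $d$, the functions $q,V_{1},V_{2}$ are nondecreasing functions of $x_{1}$ alone. When $d=2$, they solve the one-dimensional equation with the kernels $\int K_{j}(z_{1},z_{2})\,dz_{2}$, which are comparable to $|z_{1}|^{-1-\sigma}$. For $h=e_{1}$ we have $v_{j}\geq0$ and
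\begin{align}\label{eq:Telescope}
\int_{-R}^{R}\phi_{h}\,dx_{1}\leq q(R+1)-q(-R)\leq CR^{\beta},\quad R\geq1.
\end{align}
By Lemma \ref{lem:OneD}, $q$ is periodic. Being monotone, it is constant.

\emph{Step 2.} Let
\begin{align*}
I(h):=\int_{0}^{\infty}\int_{\R^{d}}N_{r}[\phi_{h}]\,dx\,\frac{dr}{r^{1+\sigma}},\qquad q^{R}(x):=R^{-\beta}\left(q(Rx)-q(0)\right).
\end{align*}
We have
\begin{align*}
(\phi_{h}*\eta_{r_{0}R})(Rx)=R^{\beta-1}\int_{0}^{1}h\cdot(q^{R}*D\eta_{r_{0}})(x+th/R)\,dt.
\end{align*}
Therefore \eqref{eq:Kato} and monotone convergence give
\begin{align}\label{eq:Ih}
I(h)\leq C|h|\liminf_{R\to\infty}R^{d-1+\beta-\sigma}\int_{\R^{d}}|q^{R}*D\eta_{r_{0}}|\,\omega\,dx.
\end{align}
Since $|q^{R}*D\eta_{r_{0}}|\leq C[q]_{\beta}$, the quantity $I(h)$ is finite, and it vanishes if $d-1+\beta<\sigma$.

\emph{Step 3.} We show that $I(h)=0$ also in the remaining case $d=2$, $\beta=\sigma-1$. Rescale $V_{1},V_{2}$ in the same way as $q$. By Lemma \ref{lem:Compact}, along some sequence $R_{k}\to\infty$ they converge locally uniformly to a $\beta$-pair, whose sum we denote by $q^{\infty}$.

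Fix a unit vector $e$. Since $I(e)<\infty$, \eqref{eq:Doubling} shows that $\int N_{r}[\phi_{e}]\,dx=o(r^{\sigma})$ as $r\to\infty$. As $\eta_{4r}(z-x)\geq cr^{-2}$ for $x,z\in B_{r}$, we obtain
\begin{align*}
\min\left\{\int_{B_{r}}\phi_{e}^{+}\,dx,\,\int_{B_{r}}\phi_{e}^{-}\,dx\right\}=o(r^{\sigma}).
\end{align*}
Fix $m\in\mathbb{N}$, and suppose that $\int_{B_{2mR_{k}}}\phi_{e}^{-}=o(R_{k}^{\sigma})$ along a subsequence. Let $t\in(0,m]$ and $n_{k}:=\lfloor tR_{k}\rfloor$. Writing $\phi_{n_{k}e}$ as a sum of $n_{k}$ translates of $\phi_{e}$, we get
\begin{align*}
\int_{B_{m}}\left(q^{R_{k}}(x+n_{k}e/R_{k})-q^{R_{k}}(x)\right)^{-}dx\leq R_{k}^{-2-\beta}\,n_{k}\int_{B_{2mR_{k}}}\phi_{e}^{-}\,dx\to0,
\end{align*}
because $1+\beta=\sigma$. Hence $q^{\infty}(x+te)\geq q^{\infty}(x)$ for all $x\in B_{m}$ and $t\in(0,m]$. If instead the integrals of $\phi_{e}^{+}$ are small along a subsequence, the opposite inequality holds. One of these alternatives occurs for infinitely many $m$. Since $e$ was arbitrary, Step 1 applies to $q^{\infty}$ and gives $q^{\infty}=0$. Dominated convergence in \eqref{eq:Ih}, along $R_{k}$, now yields $I(h)=0$.

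\emph{Step 4.} Since $I(h)=0$, the function $N_{r}[\phi_{h}]$ vanishes identically for arbitrarily large $r$. So no $\phi_{h}$ changes sign. Given a unit vector $e$, infinitely many of the functions $\phi_{2^{-n}e}$ have a common sign. By summation and continuity, $\phi_{te}$ has that sign for all $t>0$. Step 1 shows that $q$ is constant.

\emph{Step 5.} If no $\beta_{0}$ as in the statement exists, there are $\beta_{n}$-pairs $(V_{1}^{n},V_{2}^{n})$ with $\beta_{n}\downarrow\sigma-1$ and nonconstant sums $q_{n}$. After translating, dilating and normalizing, we may assume that $[q_{n}]_{\beta_{n}}=1$, $V_{j}^{n}(0)=0$ and $\max_{|x|=1}|q_{n}(x)|\geq1/2$. Then $[V_{j}^{n}]_{\beta_{n}}\leq1$. By Lemma \ref{lem:Compact}, a subsequence converges to a $(\sigma-1)$-pair with nonconstant sum. This contradicts Step 4.
\end{proof}

\subsection{Classical Solutions}\label{sub:Classical}

For the rest of this section, $d\leq2$ and Assumption \ref{as:Coef} holds with $\beta\leq\beta_{0}$. Unless otherwise indicated, constants depend only on $\sigma,\lambda,\Lambda,\beta,M$.

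To approximate the minimum in \eqref{eq:HJB} by smooth functions, we enlarge the class of equations. Let $\mathcal{M}$ be the set of nondecreasing $1$-Lipschitz functions $\Phi:\R\to\R$ with $\Phi(0)=0$, and let
\begin{align*}
F_{\Phi}[u]:=\A^{2}u+f_{2}+\Phi(q),\qquad q:=\A^{1}u+f_{1}-\A^{2}u-f_{2}.
\end{align*}
The value $F_{\Phi}[u]$ lies between $\A^{1}u+f_{1}$ and $\A^{2}u+f_{2}$, and $\Phi(t)=\min\{t,0\}$ gives the operator in \eqref{eq:HJB}. No concavity of $\Phi$ is required.

\begin{theorem}\label{thm:Apriori}
If $\Phi\in\mathcal{M}$ and $u\in C^{\sigma+\beta}$ solves $F_{\Phi}[u]=0$ in $\R^{d}$, then
\begin{align*}
\|u\|_{\sigma+\beta}\leq C\left(\|u\|_{0}+\|f\|_{\beta}\right).
\end{align*}
\end{theorem}
\begin{proof}
Let $Y:=\|u\|_{\gamma}+\|f\|_{\beta}$. We claim that for every $\eps>0$ there is $C_{\eps}$ such that
\begin{align}\label{eq:qEst}
[q]_{\beta}\leq\eps\|u\|_{\sigma+\beta}+C_{\eps}Y.
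\end{align}
Suppose that this fails for some $\eps$. The class $\mathcal{M}$ is invariant under $\Phi\mapsto\Phi(a\,\cdot)/a$ for $a>0$. Hence there is a sequence of equations, with solutions $u_{n}$, for which
\begin{align*}
[q_{n}]_{\beta}=1,\qquad\|u_{n}\|_{\sigma+\beta}\leq1/\eps,\qquad Y_{n}\to0.
\end{align*}
Choose $x_{n}\neq y_{n}$ with $|q_{n}(y_{n})-q_{n}(x_{n})|\geq\rho_{n}^{\beta}/2$, where $\rho_{n}:=|x_{n}-y_{n}|$. Let $L_{j}^{n}$ be the operator with the frozen kernel $K_{j}^{n}(x_{n},\cdot)$, and set
\begin{align*}
U_{1}^{n}:=-L_{2}^{n}u_{n},\qquad U_{2}^{n}:=L_{1}^{n}u_{n}.
\end{align*}
The frozen operators commute, so $L_{1}^{n}U_{1}^{n}+L_{2}^{n}U_{2}^{n}=0$ as distributions. By Lemma \ref{lem:Bounds}, $[U_{j}^{n}]_{\beta}\leq C/\eps$. The equation for $u_{n}$ can be written as
\begin{align}\label{eq:UPhi}
U_{1}^{n}=\Phi_{n}(q_{n})+e_{2}^{n},\qquad U_{2}^{n}=q_{n}-\Phi_{n}(q_{n})-e_{1}^{n},
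\end{align}
where $e_{j}^{n}:=\A_{n}^{j}u_{n}+f_{j}^{n}-L_{j}^{n}u_{n}$. Lemma \ref{lem:Bounds} and Assumption \ref{as:Coef} give
\begin{align*}
|e_{j}^{n}(x)-e_{j}^{n}(x_{n})|\leq CY_{n}|x-x_{n}|^{\beta}.
\end{align*}
Along a subsequence, the functions $\rho_{n}^{-\beta}(U_{j}^{n}(x_{n}+\rho_{n}\,\cdot)-U_{j}^{n}(x_{n}))$ converge locally uniformly to limits $V_{j}$. The terms $e_{j}^{n}$ in \eqref{eq:UPhi} disappear in this limit. Both $\Phi_{n}(t)$ and $t-\Phi_{n}(t)$ are nondecreasing, so \eqref{eq:Comon} holds. By Lemma \ref{lem:Compact}, $(V_{1},V_{2})$ is a $\beta$-pair. Its sum vanishes at the origin and has modulus at least $1/2$ at some unit vector. This contradicts Theorem \ref{thm:Liouville} and proves \eqref{eq:qEst}.

Since $\A^{2}u=-f_{2}-\Phi(q)$ and $\|q\|_{0}\leq CY$, we deduce that $\|\A^{2}u\|_{\beta}\leq\eps\|u\|_{\sigma+\beta}+C_{\eps}Y$. The theorem follows from Lemma \ref{lem:Linear} and \eqref{eq:Interp}.
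\end{proof}

\begin{theorem}\label{thm:Exist}
Let $\Phi\in\mathcal{M}$, $c\in C^{\beta}$ and $\inf c>0$. Then the equation $F_{\Phi}[u]=cu$ in $\R^{d}$ has a solution $u\in C^{\sigma+\beta}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:Max}, any solution in $C^{\sigma+\beta}$ satisfies $\|u\|_{0}\leq\|f\|_{\beta}/\inf c$. Theorem \ref{thm:Apriori}, with $f_{j}-cu$ in place of $f_{j}$, and \eqref{eq:Interp} then bound $\|u\|_{\sigma+\beta}$ independently of $\Phi$. By the Arzel\`a--Ascoli theorem, the set of $\Phi\in\mathcal{M}$ for which a solution exists is closed under locally uniform convergence. We may therefore assume that $\Phi'\in C_{b}^{\infty}(\R)$.

The map $(t,u)\mapsto F_{t\Phi}[u]-cu$ is then continuously differentiable from $[0,1]\times C^{\sigma+\beta}$ to $C^{\beta}$. Its derivative in $u$ is $\theta\A^{1}+(1-\theta)\A^{2}-c$, where $\theta=t\Phi'(q)\in C^{\beta}$ takes values in $[0,1]$. This is an isomorphism by Lemma \ref{lem:Linear}. Thus the set of $t$ for which $F_{t\Phi}[u]=cu$ is solvable is open and closed in $[0,1]$. It contains $0$, again by Lemma \ref{lem:Linear}.
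\end{proof}

\begin{lemma}\label{lem:Interior}
If $u\in C^{\sigma+\beta}$ solves \eqref{eq:HJB} in $B_{1/2}$, then $\|u\|_{C^{\sigma+\beta}(B_{1/4})}\leq C(\|u\|_{\beta}+\|f\|_{\beta})$.
\end{lemma}
\begin{proof}
For $k\geq0$ let $\rho_{k}:=1/2-2^{-k-2}$. Choose cutoff functions $0\leq\zeta_{k}\leq1$ which equal $1$ on $B_{\rho_{k}}$, are supported in $B_{\rho_{k}+2^{-k-4}}$, and satisfy $\|\zeta_{k}\|_{C^{3}}\leq C8^{k}$. Multiplying \eqref{eq:HJB} by $\zeta_{k}$, we see that $\zeta_{k}u$ solves \eqref{eq:HJB} in $\R^{d}$ with the running costs $\zeta_{k}f_{j}+\zeta_{k}\A^{j}u-\A^{j}(\zeta_{k}u)$.

In the part of the integral \eqref{eq:Comm} where $|z|<2^{-k-4}$, we can replace $u$ by $\zeta_{k+1}u$. The other part has $C^{\beta}$ norm at most $C32^{k}\|u\|_{\beta}$. Let $X_{k}:=\|\zeta_{k}u\|_{\sigma+\beta}$ and $Y:=\|u\|_{\beta}+\|f\|_{\beta}$. Theorem \ref{thm:Apriori}, \eqref{eq:Interp} and Young's inequality give, for every $\eps>0$,
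\begin{align*}
X_{k}\leq C32^{k}\left(\|\zeta_{k+1}u\|_{1+\beta}+Y\right)\leq\eps X_{k+1}+C_{\eps}A^{k}Y,
\end{align*}
where $A\geq32$ depends only on $\sigma$ and $\beta$. Take $\eps=1/(2A)$. Since $X_{k}\leq C8^{k}\|u\|_{\sigma+\beta}$, we have $\eps^{k}X_{k}\to0$, and iteration yields $X_{0}\leq CY$.
\end{proof}

\subsection{Viscosity Solutions}\label{sub:Visc}

We now remove the assumption that the solution is classical. As is usual for rough kernels (see~\cite{Serra}), the estimate involves the H\"older norm of $u$ in the whole space.

\begin{theorem}\label{thm:Main}
Let $d\leq2$, let $\beta_{0}>\sigma-1$ be given by Theorem \ref{thm:Liouville}, and let Assumption \ref{as:Coef} hold with $\beta\leq\beta_{0}$. If $u\in C^{\beta}$ is a viscosity solution to \eqref{eq:HJB} in $B_{1}$, then $u\in C^{\sigma+\beta}(B_{1/4})$ and
\begin{align*}
\|u\|_{C^{\sigma+\beta}(B_{1/4})}\leq C\left(\|u\|_{\beta}+\|f\|_{\beta}\right),
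\end{align*}
where $C=C(\sigma,\lambda,\Lambda,\beta,M)$.
\end{theorem}
\begin{proof}
We may assume that $\|u\|_{\beta}+\|f\|_{\beta}\leq1$. For $r\in(0,1)$, the function $g:=u*\eta_{r}$ satisfies
\begin{align*}
\|g-u\|_{0}\leq r^{\beta},\quad\|g\|_{\beta}\leq1,\quad\|g\|_{\sigma+\beta}\leq Cr^{-\sigma},\quad\|\A^{j}g+f_{j}\|_{0}\leq Cr^{\beta-\sigma}.
\end{align*}
The last bound follows from $|Dg|\leq Cr^{\beta-1}$ and $|D^{2}g|\leq Cr^{\beta-2}$. Fix smooth functions $\chi,\xi$ with values in $[0,1]$ such that $\chi=0$ on $B_{1/2}$, $\chi=1$ outside $B_{3/4}$, $\xi=1$ on $B_{3/4}$, and $\xi=0$ outside $B_{1}$. Let $c:=1+r^{-\sigma}\chi$. By Theorem \ref{thm:Exist}, there is $v\in C^{\sigma+\beta}$ such that
\begin{align}\label{eq:Penal}
\min_{j}\left(\A^{j}v+f_{j}\right)=c\,w\quad\text{in }\R^{d},\qquad w:=v-g.
\end{align}
We first show that $S:=\|w\|_{0}\leq Cr^{\beta}$ for small $r$.

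Apply Lemma \ref{lem:Max} to $w-S\xi$. If the supremum of this function is positive, then $x_{n}\notin B_{3/4}$ and $w(x_{n})>0$ for large $n$. Equation \eqref{eq:Penal} then gives
\begin{align*}
r^{-\sigma}w(x_{n})\leq\max_{j}\A^{j}w(x_{n})+Cr^{\beta-\sigma}\leq CS+Cr^{\beta-\sigma}+o(1).
\end{align*}
The same argument applies to $-w$. Hence, for some $C_{3}\geq1$,
\begin{align}\label{eq:Outside}
|u-v|\leq T:=C_{3}\left(r^{\sigma}S+r^{\beta}\right)\quad\text{outside }B_{1}.
\end{align}
Suppose that $\sup(u-v)>T$. For small $\tau$, the function $u-v*\eta_{\tau}$ attains its global maximum at a point of $B_{1}$. At this point $\min_{j}(\A^{j}(v*\eta_{\tau})+f_{j})\geq0$. As $\tau\to0$, we have $v*\eta_{\tau}\to v$ in $C^{\gamma}$, and so $\A^{j}(v*\eta_{\tau})\to\A^{j}v$ uniformly. We thus find a point where $u-v>T$ and, by \eqref{eq:Penal}, $v\geq g$. This is impossible, since $u-g\leq r^{\beta}\leq T$. The bound $v-u\leq T$ is proved in the same way. So \eqref{eq:Outside} holds in all of $\R^{d}$, and $S\leq T+r^{\beta}$. This gives $S\leq Cr^{\beta}$ as soon as $C_{3}r^{\sigma}\leq1/2$.

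Next, we apply Theorem \ref{thm:Apriori} to $v$, with $f_{j}-cw$ in place of $f_{j}$. It yields $\|w\|_{\sigma+\beta}\leq Cr^{-\sigma}(1+\|w\|_{\beta})$. Since $\|w\|_{0}\leq Cr^{\beta}$, the powers of $r$ cancel in \eqref{eq:Interp}, and
\begin{align*}
\|w\|_{\beta}\leq C\left(1+\|w\|_{\beta}\right)^{\beta/(\sigma+\beta)}.
\end{align*}
Thus $\|w\|_{\beta}$ and $\|v\|_{\beta}$ are bounded independently of $r$. In $B_{1/2}$ we have $c=1$, so there $v$ solves \eqref{eq:HJB} with the running costs $f_{j}-w$. By Lemma \ref{lem:Interior}, $\|v\|_{C^{\sigma+\beta}(B_{1/4})}\leq C$. Finally, $v\to u$ uniformly as $r\to0$.
\end{proof}

\begin{corollary}\label{cor:Lip}
Let $d\leq2$, and let the conditions in Assumption \ref{as:Coef} hold with Lipschitz continuity in place of H\"older continuity. Then every bounded Lipschitz viscosity solution to \eqref{eq:HJB} in an open set $O$ belongs to $C_{\rm loc}^{2\sigma-1+\eps}(O)$ for some $\eps=\eps(\sigma,\Lambda/\lambda)>0$. If $\sigma\geq3/2$, it belongs to $C^{2}(O)$.
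\end{corollary}
\begin{proof}
Choose $\beta\in(\sigma-1,\beta_{0}]$ with $\sigma+\beta\neq2$, and apply Theorem \ref{thm:Main} after translation and scaling.
\end{proof}

\section{Construction of Singular Solutions}\label{sec:Examples}

In this section we use generators of strictly $\sigma$-stable processes. Their kernels are
\begin{align}\label{eq:Stable}
K_{j}(z)=k_{j}(z/|z|)\,|z|^{-d-\sigma},
\end{align}
where $k_{j}$ is smooth and positive on the unit sphere $\mathbb{S}^{d-1}$. We write $L_{j}=L_{K_{j}}$. The exponent of the singularity will be determined by the phases of the two symbols, as happens for the boundary behavior of solutions to linear equations in~\cite{DRSV}.

Let $k_{j}^{\pm}:=\int_{\mathbb{S}^{d-1}}(y_{1}^{\pm})^{\sigma}k_{j}(y)\,dy$ and $\vartheta_{0}:=(2-\sigma)\pi/2$. We recall that
\begin{align*}
\int_{0}^{\infty}(e^{i\xi r}-1-i\xi r)\,r^{-1-\sigma}\,dr=\Gamma(-\sigma)(-i\xi)^{\sigma},\qquad\Gamma(-\sigma)>0.
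\end{align*}
In polar coordinates this gives, for $\xi>0$,
\begin{align}\label{eq:Symbol}
L_{j}e^{i\xi x_{1}}=-\ell_{j}e^{i\vartheta_{j}}\xi^{\sigma}e^{i\xi x_{1}},\qquad\ell_{j}e^{i\vartheta_{j}}:=\Gamma(-\sigma)\left(k_{j}^{+}e^{i\vartheta_{0}}+k_{j}^{-}e^{-i\vartheta_{0}}\right),
\end{align}
with $\ell_{j}>0$ and $|\vartheta_{j}|<\vartheta_{0}$. We set
\begin{align*}
\beta_{*}:=1-\frac{|\vartheta_{1}-\vartheta_{2}|}{\pi}\in(\sigma-1,1].
\end{align*}

\begin{theorem}\label{thm:Example}
Let $d\geq1$ and $\vartheta_{1}\neq\vartheta_{2}$. There exist $f_{1},f_{2}\in C_{b}^{\infty}$ and a bounded Lipschitz viscosity solution $u$ to \eqref{eq:Intro} in $\R^{d}$ which, for every $\beta>\beta_{*}$, fails to be $C^{\sigma+\beta}$ in every neighborhood of the origin.
\end{theorem}
\begin{proof}
We may assume that $\vartheta_{1}>\vartheta_{2}$. Let $\alpha:=(\vartheta_{1}+\vartheta_{2})/2$ and
\begin{align*}
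u(x):=\operatorname{Re}\left(e^{-i\alpha}\int_{1}^{\infty}\xi^{-1-\sigma-\beta_{*}}e^{i\xi x_{1}}\,d\xi\right).
\end{align*}
Then $u\in C^{s}$ for every non-integer $s<\sigma+\beta_{*}$. By \eqref{eq:Symbol}, $L_{j}u(x)=-\ell_{j}\operatorname{Re}(e^{i(\vartheta_{j}-\alpha)}J(x_{1}))$, where
\begin{align*}
J(t):=\int_{1}^{\infty}\frac{e^{i\xi t}}{\xi^{1+\beta_{*}}}\,d\xi=\Gamma(-\beta_{*})|t|^{\beta_{*}}e^{-i\frac{\pi}{2}\beta_{*}\operatorname{sgn}t}+\frac{1}{\beta_{*}}-\int_{0}^{1}\frac{e^{i\xi t}-1}{\xi^{1+\beta_{*}}}\,d\xi.
\end{align*}
The function $J$ is bounded. The last integral is smooth in $t$, and its derivatives of positive order are bounded. We have $\Gamma(-\beta_{*})<0$ and
\begin{align*}
\vartheta_{1}-\alpha=\alpha-\vartheta_{2}=\frac{\pi}{2}(1-\beta_{*}).
\end{align*}
Hence the first term of $J$ contributes $c_{1}(x_{1}^{+})^{\beta_{*}}$ to $L_{1}u$ and $c_{2}(x_{1}^{-})^{\beta_{*}}$ to $L_{2}u$, where $c_{j}:=\ell_{j}|\Gamma(-\beta_{*})|\sin(\pi\beta_{*})>0$.

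Let $\zeta\in C_{c}^{\infty}(\R)$ be nonnegative and equal to $1$ near $0$. Then the functions
\begin{align*}
f_{1}:=c_{1}\zeta(x_{1})(x_{1}^{+})^{\beta_{*}}-L_{1}u,\qquad f_{2}:=c_{2}\zeta(x_{1})(x_{1}^{-})^{\beta_{*}}-L_{2}u
\end{align*}
belong to $C_{b}^{\infty}$. The functions $L_{j}u+f_{j}$ are nonnegative and their product vanishes. Thus \eqref{eq:Intro} holds pointwise, and therefore in the viscosity sense.

Suppose that $u$ is $C^{\sigma+\beta}$ near the origin for some $\beta>\beta_{*}$. Decreasing $\beta$, we may assume that $\beta<1$ and $\sigma+\beta\neq2$. Let $\chi$ be a cutoff function with small support which equals $1$ near the origin. Then $L_{1}(\chi u)\in C^{\beta}$ by Lemma \ref{lem:Bounds}, and $L_{1}((1-\chi)u)$ is Lipschitz near the origin. So $(x_{1}^{+})^{\beta_{*}}$ is $C^{\beta}$ near the origin, which is false.
\end{proof}

\begin{corollary}\label{cor:Sharp}
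Let $d\geq1$ and $\beta>\sigma-1$. There are kernels \eqref{eq:Stable}, running costs $f_{1},f_{2}\in C_{b}^{\infty}$, and a bounded Lipschitz viscosity solution to \eqref{eq:Intro} which is not $C^{\sigma+\beta}$ near the origin. In particular, the exponent $2\sigma-1$ and the threshold $3/2$ in Corollary \ref{cor:Lip} are optimal.
\end{corollary}
\begin{proof}
Take $k_{1}(y)=e^{\tau y_{1}}$ and $k_{2}(y)=e^{-\tau y_{1}}$. As $\tau\to\infty$, we have $\vartheta_{1}=-\vartheta_{2}\to\vartheta_{0}$, and so $\beta_{*}\to\sigma-1$. It remains to apply Theorem \ref{thm:Example}. If $\sigma<3/2$, we can choose $\beta\in(\sigma-1,2-\sigma)$ and obtain a solution which is not $C^{2}$.
\end{proof}

On the line, the solutions of Theorem \ref{thm:Example} give the exact threshold for each pair of stable generators.

\begin{theorem}\label{thm:Line}
Let $d=1$, let $K_{1},K_{2}$ be given by \eqref{eq:Stable}, and let Assumption \ref{as:Coef} hold with $\beta<\beta_{*}$. Then the conclusion of Theorem \ref{thm:Main} holds, with a constant which also depends on $K_{1}$ and $K_{2}$.
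\end{theorem}
\begin{proof}
In Subsections \ref{sub:Classical} and \ref{sub:Visc}, the condition $\beta\leq\beta_{0}$ was used only to exclude the blow-up limit in Theorem \ref{thm:Apriori}. The kernels \eqref{eq:Stable} are unchanged by translation and scaling. So it suffices to show that a $\beta$-pair with these kernels is constant.

Since $\beta<\sigma$, Steps 2 and 4 in the proof of Theorem \ref{thm:Liouville} show that $q$ is monotone, and we may assume that it is nondecreasing. The increments $v_{j}=V_{j}(\cdot+1)-V_{j}$ are then nonnegative and satisfy \eqref{eq:Telescope}. Fix $\mu$ with $\max\{\beta,\sigma-1\}<\mu<\beta_{*}$, so that $v_{j}p^{-\mu}$ is integrable. Let $\alpha:=(\vartheta_{1}+\vartheta_{2})/2$ and
\begin{align*}
P(x):=\operatorname{Re}\left(e^{i\alpha}(1-ix)^{\sigma-\mu}\right)=\operatorname{Re}\left(\frac{e^{i\alpha}}{\Gamma(\mu-\sigma)}\int_{0}^{\infty}\left(e^{-\xi(1-ix)}-1\right)\xi^{\mu-\sigma-1}\,d\xi\right).
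\end{align*}
The adjoint $L_{j}^{*}$ satisfies \eqref{eq:Symbol} with $-\vartheta_{j}$ in place of $\vartheta_{j}$, and $\Gamma(\mu-\sigma)<0$. Therefore
\begin{align*}
L_{j}^{*}P(x)=\frac{\ell_{j}\Gamma(\mu)}{|\Gamma(\mu-\sigma)|}\operatorname{Re}\left(e^{i(\alpha-\vartheta_{j})}(1-ix)^{-\mu}\right)>0,
\end{align*}
because $|\alpha-\vartheta_{j}|+\pi\mu/2<\pi/2$.

Let $P_{R}:=\zeta(\cdot/R)P$ for $R\geq1$, where $\zeta\in C_{c}^{\infty}(\R)$ equals $1$ near $0$. Then $|D^{k}P_{R}|\leq Cp^{\sigma-\mu-k}$ for $k=0,1,2$. Splitting the integral at $|z|=p(x)/2$, we get $|L_{j}^{*}P_{R}|\leq Cp^{-\mu}$, and $L_{j}^{*}P_{R}\to L_{j}^{*}P$ pointwise as $R\to\infty$. We test $L_{1}v_{1}+L_{2}v_{2}=0$ with $P_{R}$ and let $R\to\infty$ to obtain
\begin{align*}
\int_{\R}\left(v_{1}L_{1}^{*}P+v_{2}L_{2}^{*}P\right)dx=0.
\end{align*}
Hence $v_{1}=v_{2}=0$. The function $q$ is thus periodic and monotone, and so it is constant.
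\end{proof}

\end{document}
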